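\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\wh}{\widehat\omega}
\newcommand{\ld}{\underline\delta}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\numberwithin{equation}{section}
\title[Dimensions for uniform exponents in two variables]{Exact Hausdorff dimensions for uniform exponents of linear forms in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We compute the Hausdorff dimension of the set of real $2\times2$ matrices with any prescribed uniform Diophantine exponent. This solves the $2\times2$ case of a problem of Bugeaud, Cheung and Chevallier, a case for which Das, Fishman, Simmons and Urba\'nski reported having no conjectural formula. Once trivially singular matrices are removed, the dimension is a continuous function of the exponent $\omega>1$ with three algebraic pieces. If they are kept, it has exactly one discontinuity, at $\omega=2$.

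More generally, we find the dimension for $m\times2$ matrices for all $m\geq2$ and all $\omega>1$. It equals $(m+1)/\omega$ when $\omega\geq1+1/m$. For each $\omega<1$ we also obtain an exact formula when $m$ exceeds an explicit bound.

The proofs use the variational principle in parametric geometry of numbers. The upper bounds come from a nondecreasing potential and a sharp estimate for its growth over suitably chosen cycles of an arbitrary template. Self-similar templates show that these bounds are optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $A\in M_{m,n}(\R)$. The \emph{uniform exponent} $\wh(A)$ is the supremum of the numbers $\omega$ for which the inequalities
\[
 \|Aq+p\|_\infty\leq Q^{-\omega},\qquad 0<\|q\|_\infty\leq Q
\]
have a solution $(p,q)\in\Z^m\times\Z^n$ for every sufficiently large $Q$. Dirichlet's theorem gives $\wh(A)\geq n/m$, and equality holds for almost every $A$. A matrix with $\wh(A)>n/m$ is singular. By the work of Cheung \cite{Cheung}, Cheung and Chevallier \cite{CC}, Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, the singular matrices form a set of Hausdorff dimension $mn-mn/(m+n)$ when $mn>1$.

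Bugeaud, Cheung and Chevallier \cite[Problem~2]{BCC} asked for the Hausdorff dimensions of the level and superlevel sets of $\wh$. For a single linear form, estimates go back to Baker \cite{Baker1,Baker2} and Rynne \cite{Rynne}. For the sizes $1\times2$ and $2\times1$, which are equivalent by Jarn\'ik's identity, the dimension of the superlevel sets was found for large exponents in \cite{BCC}, and a formula for all exponents was obtained in \cite[Theorem~3.9]{DFSU}.

For other sizes, \cite[Theorems~3.5--3.8]{DFSU} give the packing dimension when $n\geq2$, and describe the Hausdorff dimension near the two ends of the range of exponents, up to unspecified constants. The size $2\times2$ is exceptional in these results. The dimension of the set $\{\wh=\omega\}$ is then $3-\Theta(\omega-1)$ as $\omega\downarrow1$, whereas for every other size the drop has order $\sqrt{\omega-n/m}$. As $\omega\to\infty$, the dimension for $2\times2$ matrices is $\Theta(1/\omega)$. Exact formulas are listed as an open problem in \cite[Section~5]{DFSU}, where $2\times2$ is named as a size for which not even a conjectural formula is available.

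We treat systems of linear forms in two variables. From now on $n=2$ and $d=m+2$. For $0<\omega<\infty$, define
\[
 \begin{aligned}
 \cL_m(\omega)&=\{A\in M_{m,2}(\R):\wh(A)=\omega\},\\
 \cU_m(\omega)&=\{A\in M_{m,2}(\R):\wh(A)\geq\omega,\ Aq\notin\Z^m\text{ for all }q\in\Z^2\setminus\{0\}\}.
 \end{aligned}
\]
These are the sets in \cite[Problem~2]{BCC}, and $\cL_m(\omega)\subseteq\cU_m(\omega)$. Let $h_{A,1}(t)\leq\cdots\leq h_{A,d}(t)$ be the logarithms of the successive minima of the lattice
\[
 \{(e^{t/m}(Aq+p),e^{-t/2}q):(p,q)\in\Z^m\times\Z^2\}.
\]
As in \cite{DFSU}, the matrix $A$ is \emph{trivially singular} if one of the gaps $h_{A,i+1}(t)-h_{A,i}(t)$ tends to infinity. A star on a set of matrices means that its trivially singular elements have been removed.

\begin{theorem}\label{thm:two}
Let $\omega_2=1.3187\ldots$ be the root of $12\omega^3-13\omega^2-6\omega+3$ in $(1,3/2)$, and put
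\[
 \Delta_2(\omega)=
 \begin{cases}
 3-\dfrac{(\omega-1)\bigl(2+\sqrt{3\omega+3}\bigr)^2}{(3\omega-1)^2},&1<\omega\leq\omega_2,\\[10pt]
 \dfrac{9-4\omega}{3-\omega},&\omega_2\leq\omega\leq3/2,\\[10pt]
 \dfrac3\omega,&\omega\geq3/2.
 \end{cases}
\]
For every $\omega>1$ we have $\dimH\cL_2^*(\omega)=\dimH\cU_2^*(\omega)=\Delta_2(\omega)$, and
\[
 \dimH\cL_2(\omega)=\begin{cases}2,&\omega=2,\\ \Delta_2(\omega),&\text{otherwise},\end{cases}
 \qquad
 \dimH\cU_2(\omega)=\begin{cases}2,&3/2\leq\omega\leq2,\\ \Delta_2(\omega),&\text{otherwise}.\end{cases}
\]
\end{theorem}

The exponent $1$ occurs on a set of full measure, and the theorem gives dimension $0$ for the set $\bigcap_\omega\cU_2(\omega)$ corresponding to the exponent $\infty$. Thus \cite[Problem~2]{BCC} is completely solved for $2\times2$ matrices. The constants in the estimates of \cite{DFSU} can be read off; in particular,
\[
 \Delta_2(\omega)=3-\Bigl(\frac52+\sqrt6\Bigr)(\omega-1)+O\bigl((\omega-1)^2\bigr).
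\]
On $(1,\infty)$, the function $\omega\mapsto\dimH\cL_2^*(\omega)$ is continuous and decreasing, as predicted in \cite[Conjecture~2.10]{DFSU2017}. Both properties fail without the star, since $\Delta_2(2)=3/2$.

The three pieces persist for more linear forms. For $m\geq2$, let $\omega_m$ be the solution in $(1,1+1/m)$ of
\begin{equation}\label{eq:threshold}
 m(m+1)(\omega^2-1)(m\omega-2)=(m+1-\omega)^2.
\end{equation}
The solution exists and is unique, because the difference of the two sides is increasing on this interval and changes sign. Set
\begin{equation}\label{eq:Delta}
 \Delta_m(\omega)=
 \begin{cases}
 m+1-\left(\dfrac{\sqrt{m(m\omega-2)}+\sqrt{(m+1)(\omega^2-1)}}{(m+1)\omega-1}\right)^{2},&1<\omega\leq\omega_m,\\[14pt]
 m+\dfrac{m+1-m\omega}{m+1-\omega},&\omega_m\leq\omega\leq1+\frac1m,\\[10pt]
 \dfrac{m+1}\omega,&\omega\geq1+\frac1m.
 \end{cases}
\end{equation}
For $m=2$ this is the function in Theorem~\ref{thm:two}.

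\begin{theorem}\label{thm:above}
For $m\geq3$ and $\omega>1$, each of $\cL_m(\omega)$, $\cU_m(\omega)$, $\cL_m^*(\omega)$ and $\cU_m^*(\omega)$ has Hausdorff dimension $\Delta_m(\omega)$.
\end{theorem}

When $m\geq3$, the Dirichlet exponent $2/m$ is smaller than one. Exponents below one obey a different formula.

\begin{theorem}\label{thm:below}
Suppose that $0<\omega<1$ and
\begin{equation}\label{eq:range}
 m\geq\frac2\omega+\frac2{(1-\sqrt\omega)^2}.
\end{equation}
Then each of $\cL_m(\omega)$, $\cU_m(\omega)$, $\cL_m^*(\omega)$ and $\cU_m^*(\omega)$ has Hausdorff dimension
\begin{equation}\label{eq:below}
 2m-\left(\frac{\sqrt{m\omega-2}+\sqrt{(m+2)\omega}}{1+\omega}\right)^2.
\end{equation}
\end{theorem}

For example, $\dimH\cL_{16}(1/4)=24$. Some restriction on $\omega$ is necessary. Indeed, for $m\geq3$ the expression \eqref{eq:below} tends to $m+2/(m+\sqrt{m^2-4})$ as $\omega\uparrow1$, which is less than the limit $m+2/m$ of $\Delta_m(\omega)$ as $\omega\downarrow1$. We do not determine the dimension for those $m\geq3$ and $2/m<\omega\leq1$ that are not covered by Theorem~\ref{thm:below}.

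\medskip
\noindent\textbf{Outline of the proof.}
The variational principle of \cite{DFSU} expresses each dimension as a supremum, over piecewise-linear maps called templates, of the lower limit of the average of a contraction rate $\delta$. We compare $\delta$ with the derivative of a potential, a technique used in \cite{DFSU} and by Mirzadeh \cite{Mirzadeh}. Here a pointwise comparison does not suffice. The averages of $\delta$ oscillate, so we must also locate the times at which they are small and measure the loss accumulated before those times.

In suitable coordinates, a template consists of nondecreasing functions $P_1\leq\cdots\leq P_d$. Section~\ref{sec:templates} attaches to them two \emph{resting levels} and shows that these never decrease. In Section~\ref{sec:pointwise} we prove that, for $\omega>1$, the function
\[
 E(t)=(m+1)\bigl(P_1(t)+P_2(t)\bigr)-\int^t\delta
\]
is nondecreasing. The main step is in Section~\ref{sec:cycles}. There we find times $u_k\to\infty$ with
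\[
 E(u_{k+1})-E(u_k)\geq(m\omega-2)P_1(u_{k+1}).
\]
This choice of times plays the role of the acceleration of the sequence of best approximations in \cite{Cheung,CC,BCC}. It reduces the upper bound to maximizing a function of one variable.

Section~\ref{sec:above} carries out the maximization and proves Theorems~\ref{thm:two} and~\ref{thm:above}. Section~\ref{sec:below} proves Theorem~\ref{thm:below}, for which only the lower resting level is needed. In both sections the lower bounds come from templates that are eventually invariant under a dilation, as in the constructions of \cite{DFSU}.

\section{Templates and resting levels}\label{sec:templates}

Templates were introduced in \cite{DFSU2017,DFSU}, extending the parametric geometry of numbers of Schmidt and Summerer \cite{SS} and Roy \cite{Roy}. Given an $m\times2$ template $f$, we subtract a constant from all coordinates so that $\sum_i f_i=0$, and put
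\begin{equation}\label{eq:change}
 P_i(t)=\frac{2m}{d}\Bigl(f_i(t)+\frac t2\Bigr).
\end{equation}
This sends the extreme slopes $-1/2$ and $1/m$ to $0$ and $1$, and the template axioms take the following form.

An \emph{$m$-system} is a continuous map $P=(P_1,\ldots,P_d):[t_0,\infty)\to\R^d$, piecewise linear with finitely many pieces on bounded intervals, such that:
\begin{enumerate}
 \item[(S1)] $P_1\leq\cdots\leq P_d$ and $P_1(t)+\cdots+P_d(t)=mt$;
 \item[(S2)] $0\leq P_i'\leq1$ for every $i$;
 \item[(S3)] if $P_j<P_{j+1}$ on an interval, then $P_1+\cdots+P_j$ is convex there and has integer slopes.
\end{enumerate}
Normalized templates correspond exactly to systems with $t_0=0$. Unless stated otherwise, derivatives are right derivatives.

\smallskip
\noindent\textit{Blocks and the contraction rate.}
The \emph{blocks} at time $t$ are the maximal sets of indices whose coordinates agree on $(t,t+\varepsilon)$ for small $\varepsilon>0$. They are intervals of integers, and we order them increasingly. For a block $B$, put
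\[
 p_B=\sum_{i\in B}P_i'(t),\qquad q_B=|B|-p_B.
\]
By (S1)--(S3), these are nonnegative integers with $\sum_Bp_B=m$ and $\sum_Bq_B=2$. Each coordinate in $B$ has slope $1-q_B/|B|$. The contraction rate of \cite[Definition~4.5]{DFSU}, written with block counts as in \cite[Section~2]{Mirzadeh}, is
\begin{equation}\label{eq:delta}
 \delta(t)=\sum_{B\leq B'}p_Bq_{B'}=2m-\sum_{B<B'}q_Bp_{B'}.
\end{equation}
We define $D$, $\ld(P)$ and $\wh(P)$ by
\[
 D(t)=\int_{t_0}^t\delta(u)\,du,\qquad
 \ld(P)=\liminf_{t\to\infty}\frac{D(t)}t,\qquad
 \frac1{1+\wh(P)}=\limsup_{t\to\infty}\frac{P_1(t)}t.
\]
A system is \emph{trivially singular} if $P_{i+1}-P_i\to\infty$ for some $i$.

\smallskip
\noindent\textit{The variational principle.}
Let $\mathcal B$ be a Borel set of continuous maps $[0,\infty)\to\R^d$ that is closed under bounded perturbations. By \cite[Theorem~4.6]{DFSU}, the Hausdorff dimension of $\{A:h_A\in\mathcal B\}$ is the supremum of $\ld$ over the templates in $\mathcal B$.

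The Dani correspondence \cite[Theorem~3.3]{DFSU} can be written as
\[
 \frac1{1+\wh(A)}=\limsup_{t\to\infty}\frac{2m}{dt}\Bigl(h_{A,1}(t)+\frac t2\Bigr).
\]
It is also immediate from the definition of the lattice that $h_{A,1}(t)+t/2$ is bounded precisely when $Aq\in\Z^m$ for some nonzero $q\in\Z^2$. Thus all our conditions are conditions on $h_A$ that are unaffected by bounded perturbations. They are Borel, since they can be tested along rational times. Hence
\begin{equation}\label{eq:VP}
 \begin{aligned}
 \dimH\cL_m(\omega)&=\sup\{\ld(P):\wh(P)=\omega\},\\
 \dimH\cU_m(\omega)&=\sup\{\ld(P):\wh(P)\geq\omega,\ P_1\text{ is unbounded}\},
 \end{aligned}
\end{equation}
where $P$ ranges over the $m$-systems on $[0,\infty)$. For the starred sets, one omits the trivially singular systems.

\smallskip
\noindent\textit{Admissible systems.}
We call $P$ \emph{$\omega$-admissible} if $P_1$ is unbounded and
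\begin{equation}\label{eq:admissible}
 0<P_1(t)\leq\frac t{1+\omega},\qquad P_d(t)\leq t
\end{equation}
throughout its domain. Suppose that $P_1$ is unbounded and $0<\omega<\wh(P)$. Since $P_d(t)-t$ is bounded above, for large $s$ the system with coordinates $P_i(t-s)+ms/d$ is $\omega$-admissible on a half-line. This translation preserves $\ld$, so it will be enough to prove upper bounds for admissible systems.

If the lowest block of an $\omega$-admissible system is $\{1,\ldots,j\}$, then
\[
 \frac{j\omega t}{1+\omega}\leq j\bigl(t-P_1(t)\bigr)\leq\sum_{i=1}^d\bigl(t-P_i(t)\bigr)=2t.
\]
Consequently,
\begin{equation}\label{eq:size}
 j\leq2+\frac2\omega.
\end{equation}

\smallskip
\noindent\textit{Resting levels.}
List the blocks at time $t$ in increasing order, taking each block $B$ exactly $q_B$ times. The list has two entries $B_1\leq B_2$. For $k=1,2$, the \emph{resting level} $r_k(t)$ is the common value of the coordinates in $B_k$, and we put
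\[
 c_k(t)=\sum_{B>B_k}p_B\geq0.
\]
Then \eqref{eq:delta} becomes
\begin{equation}\label{eq:cost}
 \delta=2m-c_1-c_2.
\end{equation}
Write $y_+=\max\{y,0\}$, and for $a\in\R$ set
\[
 \Phi_a(t)=\sum_{i=1}^d\bigl(P_i(t)-a\bigr)_+.
\]

\begin{lemma}[Monotonicity of the resting levels]\label{lem:rest}
The functions $r_1$ and $r_2$ are nondecreasing. If $r_k(T)=a$, then $c_k(t)\geq\Phi_a'(t)$ for almost every $t\leq T$.
\end{lemma}

\begin{proof}
The blocks and slopes change only at a locally finite set of times. Between two such times, $r_k$ agrees with one coordinate of $P$ and is therefore nondecreasing.

Now fix $t>t_0$ and $y\in\R$, and let $j$ be the number of indices with $P_i(t)\leq y$. Either $j\in\{0,d\}$, or $P_j<P_{j+1}$ near $t$. Thus, for either choice of sign,
\[
 \#\{k:r_k(t\pm)\leq y\}=j-(P_1+\cdots+P_j)'(t\pm).
\]
By (S1) and (S3), this number is no larger at $t+$ than at $t-$. Since $y$ is arbitrary, $r_k(t+)\geq r_k(t-)$, which proves monotonicity.

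For almost every $t$, the number $c_k(t)$ is the sum of the slopes of the coordinates greater than $r_k(t)$, while $\Phi_a'(t)$ is the sum of the slopes of those greater than $a$. The second assertion follows because $r_k(t)\leq a$ for $t\leq T$.
\end{proof}

\section{Pointwise estimates}\label{sec:pointwise}

In this section and the next, we assume that
\[
 m\geq1,\qquad \omega>\max\{1,2/m\},
\]
and that $P$ is an $\omega$-admissible $m$-system. The case $m=1$ will be used for trivially singular matrices. By \eqref{eq:size}, the size $j$ of the lowest block always satisfies
\begin{equation}\label{eq:small}
 j\leq3,\qquad j<d.
\end{equation}
We introduce the positive constants
\[
 \theta=\omega-1,\qquad \psi=m\omega-2,
\]
and the functions
\[
 S=P_1+P_2,\qquad \eta(t)=t-S(t),\qquad E=(m+1)S-D.
\]
We refer to $\eta$ as the \emph{depth} and to $E$ as the \emph{potential}. By \eqref{eq:cost},
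\begin{equation}\label{eq:Eprime}
 E'=(m+1)S'-2m+c_1+c_2.
\end{equation}

\begin{lemma}[Derivative of the potential]\label{lem:pointwise}
We have $E'\geq0$ at all times. Moreover:
\begin{enumerate}
 \item[(i)] if $\eta'>0$, then $r_2=P_2$, and either $P_1'=0$ or $P_d'=1$;
 \item[(ii)] if $\eta'\leq0$, then $E'\geq c_2$;
 \item[(iii)] if $P_1'=0$, then $E'=(m+1)P_2'-m+c_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{eq:etaprime}
 1+\eta'=(1-P_1')+(1-P_2').
\end{equation}

Suppose that $\eta'>0$. If the indices $1$ and $2$ lie in different blocks $\{1\}$ and $\{2,\ldots,j\}$, then both terms on the right of \eqref{eq:etaprime} are positive, so each of these blocks has $q_B=1$. Thus $P_1'=0$, $r_2=P_2$, and
\[
 \delta=j-2=(j-1)S'\leq(m+1)S'.
\]
If they lie in the same block $B=\{1,\ldots,j\}$, then $2q_B/j>1$, so $q_B=2$ and $r_2=P_2$. Since $j<d$, we have $P_d'=1$ and
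\[
 \delta=2(j-2)=jS'\leq(m+1)S'.
\]
This proves (i), and it shows that $E'\geq0$ when $\eta'>0$.

Next suppose that $\eta'\leq0$. Let $B$ be the lowest block with $q_B>0$, let $j$ be its largest index, and put $k=j+1-q_B$. Then $c_1=m+1-k$, so $k\leq m+1$. Equation \eqref{eq:Eprime} gives
\[
 E'-c_2=2-k-(m+1)\eta',
\]
which is nonnegative if $k\leq2$.

If $k\geq3$, then $j\geq3$, and we claim that $1+\eta'\leq2/k$. Coordinates below $B$ have slope one, so \eqref{eq:etaprime} gives $1+\eta'=|B\cap\{1,2\}|\,q_B/|B|$. If $1\in B$, then \eqref{eq:small} forces $j=k=3$ and $q_B=1$, and this quantity is $2/3$. If $B=\{2,\ldots,j\}$, it is $1/(k-1)$ when $q_B=1$ and $2/k$ when $q_B=2$. In all other cases it vanishes. The claim follows, and hence
\[
 E'-c_2\geq m+3-k-\frac{2(m+1)}k=\frac{(k-2)(m+1-k)}k\geq0.
\]
This proves (ii) and completes the proof that $E'\geq0$.

Finally, if $P_1'=0$, the lowest block has $p_B=0$. Then $c_1=m$, and (iii) follows from \eqref{eq:Eprime}.
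\end{proof}

\begin{lemma}[Last coordinate of slope one]\label{lem:top}
Let $m\geq2$ and $u\leq T$. If $P_d'=1$ on $[u,T)$ and $\eta(T)\geq\eta(u)$, then
\[
 D(T)-D(u)\leq m(T-u).
\]
\end{lemma}

\begin{proof}
On $[u,T)$ the highest block has $q_B=0$, so $c_1,c_2\geq1$. For $m=2$, equation \eqref{eq:cost} gives $\delta\leq2$, as required.

Let $m\geq3$. Deleting the index $d$ produces block counts with totals $(m-1,2)$, and it changes neither $S'$ nor the first sum in \eqref{eq:delta}. The lowest block still has size at most $3<d-1$. The proof of $\delta\leq(m+1)S'$ in Lemma~\ref{lem:pointwise} used only the block counts and \eqref{eq:small}. Applied to the new counts, it gives $\delta\leq mS'=m(1-\eta')$. Integrating over $[u,T]$ proves the lemma.
\end{proof}

\begin{lemma}[Lower bound for the depth]\label{lem:depth}
If $P_1'(u)>0$, then $\eta(u)\geq\theta P_2(u)$.
\end{lemma}

\begin{proof}
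If $P_1(u)<P_2(u)$, then (S3) shows that $P_1$ has slope one from time $u$ until it meets $P_2$. By \eqref{eq:admissible}, they must meet. So in every case there is $t\geq u$ with $P_1(t)=P_2(t)$ and $t-P_1(t)=u-P_1(u)$. It follows that
\[
 u-P_1(u)=t-P_1(t)\geq\omega P_1(t)=\omega P_2(t)\geq\omega P_2(u).
\]
Subtracting $P_2(u)$ gives the result.
\end{proof}

\section{The potential and the cycle argument}\label{sec:cycles}

We say that a system is \emph{reduced} if $P_d'<1$ at arbitrarily large times. In this section $P$ is assumed to be reduced, in addition to the hypotheses of Section~\ref{sec:pointwise}.

At a time when $P_d'<1$, the upper resting level is $P_d$. At a time when the depth increases, it is $P_2$. Since this level never decreases, all the coordinates $P_2,\ldots,P_d$ must reach or pass it between two such times. The next lemma measures the resulting growth of the potential.

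\begin{lemma}[Growth over a cycle]\label{lem:cycle}
There are times $u_k\leq T_k$, $k\geq0$, with $u_k$ increasing to infinity, such that the following hold with $a_k=P_1(u_k)$:
\begin{enumerate}
 \item[(a)] $P_1'(u_k)>0$, and $P_d'=1$ on $[u_k,T_k)$;
 \item[(b)] $\eta(T_k)\geq\max\{\eta(u_k),\theta a_{k+1}\}$;
 \item[(c)] $E(u_{k+1})\geq E(u_k)+\psi a_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $P_1$ is unbounded, $P_1'>0$ at arbitrarily large times. By Lemma~\ref{lem:depth}, the depth is unbounded above, so $\eta'>0$ at arbitrarily large times as well. Choose $u_0$ with $P_1'(u_0)>0$. Given $u_k$, define successively
\[
 \begin{aligned}
 w&=\min\{t\geq u_k:P_d'(t)<1\},\\
 \sigma&=\min\{t\geq w:\eta'(t)>0\},\\
 u_{k+1}&=\min\{t\geq\sigma:P_1'(t)>0\}.
 \end{aligned}
\]
The minima exist because right derivatives are right-continuous step functions. By Lemma~\ref{lem:pointwise}(i), the three conditions cannot hold simultaneously. Hence $P'$ changes at some point of $(u_k,u_{k+1}]$. In particular, $u_{k+1}>u_k$ and $u_k\to\infty$.

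Put $a=a_{k+1}=P_1(\sigma)$, and let $\tau$ be the first time at which $P_1=a$. Then $u_k<\tau\leq\sigma$, and $P_1$ is constant on $[\tau,\sigma]$. We claim that
\begin{equation}\label{eq:contact}
 P_1(\tau)=P_2(\tau)=a.
\end{equation}
The left derivative of $P_1$ at $\tau$ is positive. If $P_1(\tau)<P_2(\tau)$, then (S3) would give $P_1'(\tau)=1$. This would force $\tau=\sigma$ and $\eta'(\sigma)\leq0$, a contradiction.

Set $v=\min\{w,\tau\}$. The interval $[v,\tau)$ is empty or contained in $[w,\sigma)$, so $\eta'\leq0$ on it. Let $T_k$ be a point at which $\eta$ attains its maximum on $[u_k,v]$. Then (a) holds because $T_k\leq w$. By \eqref{eq:contact} and \eqref{eq:admissible},
\[
 \eta(T_k)\geq\eta(v)\geq\eta(\tau)=\tau-2a\geq\theta a,
\]
and (b) follows.

To prove (c), put $b=P_2(\sigma)$. Lemma~\ref{lem:pointwise}(i) gives $r_2(\sigma)=b$, and $P_d'(w)<1$ gives $r_2(w)=P_d(w)$. By Lemma~\ref{lem:rest}, we obtain $P_d(v)\leq P_d(w)\leq b$. Therefore
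\[
 \Phi_b(v)=0,\qquad \Phi_b(\sigma)=m\sigma-a-(m+1)b.
\]
The same lemma shows that $c_2\geq\Phi_b'$ almost everywhere on $[v,\sigma]$. We now apply Lemma~\ref{lem:pointwise}(ii) on $[v,\tau)$ and Lemma~\ref{lem:pointwise}(iii) on $[\tau,\sigma)$. Using \eqref{eq:contact}, we find
\[
 \begin{aligned}
 E(\sigma)-E(v)
 &\geq\Phi_b(\sigma)-\Phi_b(v)+(m+1)(b-a)-m(\sigma-\tau)\\
 &=m\tau-(m+2)a\\
 &\geq(m\omega-2)a.
 \end{aligned}
\]
Since $E$ is nondecreasing and $u_k\leq v\leq\sigma\leq u_{k+1}$, this proves (c).
\end{proof}

For large exponents, the contribution of the most recent cycle is already enough.

\begin{lemma}[One-cycle bound]\label{lem:one}
We have $\ld(P)\leq m+1$ and
\begin{equation}\label{eq:one}
 \ld(P)\leq\max\Bigl\{\frac{m+1}\omega,\frac{2m+4-m\omega}{\omega+1}\Bigr\}\leq\frac{m+2}\omega.
\end{equation}
If $m\geq2$ and $\omega\geq1+1/m$, then $\ld(P)\leq(m+1)/\omega$.
\end{lemma}

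\begin{proof}
Put $b_k=P_2(u_k)$. Lemmas~\ref{lem:cycle}(c) and~\ref{lem:depth} give, for $k\geq1$,
\[
 D(u_k)\leq(m+1)(a_k+b_k)-\psi a_k-E(u_0),\qquad u_k\geq a_k+\omega b_k.
\]
In particular $\ld(P)\leq m+1$. Let $M$ be the maximum in \eqref{eq:one}. The linear inequality
\[
 (m+1)(a+b)-\psi a\leq M(a+\omega b)
\]
holds for $a=0$ and for $a=b$, and hence for $0\leq a\leq b$. Thus $D(u_k)\leq Mu_k-E(u_0)$, and $\ld(P)\leq M$.

The second inequality in \eqref{eq:one} amounts to $m\omega^2-(m+2)\omega+m+2\geq0$. It holds because the discriminant $(m+2)(2-3m)$ is negative. The last assertion follows from the identity
\[
 (m+1)(\omega+1)-\omega(2m+4-m\omega)=(\omega-1)(m\omega-m-1)+(m-2)\omega.\qedhere
\]
\end{proof}

For smaller exponents, all earlier cycles must be taken into account. For $0\leq x<1$, define
\begin{equation}\label{eq:F}
 \beta(x)=\min\{1,(m-1)x+m\theta\},\qquad
 F(x)=\frac{(m+1)\bigl(x+\beta(x)\bigr)-\dfrac{\psi x}{1-x}}{\theta+x+\beta(x)}.
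\end{equation}
We use the same formula for $\beta$ at $x=1$.

\begin{lemma}[Accumulated bound]\label{lem:many}
If $m\geq2$ and $1<\omega<1+1/m$, then $\ld(P)\leq\sup_{0\leq x<1}F(x)$.
\end{lemma}

\begin{proof}
Since $m\theta<1$, we have $F(0)=m$. It therefore suffices to show that every $s$ with $m<s<\ld(P)$ is at most some value of $F$. Put $\gamma=m+1-s$, which lies in $(0,1)$ by Lemma~\ref{lem:one}. Write
\[
 b_k=P_2(u_k),\qquad H_k=\eta(T_k),\qquad z_k=H_k-\eta(u_k)\geq0.
\]

Lemma~\ref{lem:top} and the monotonicity of $E$ give, respectively,
\[
 D(T_k)-D(u_k)\leq m(T_k-u_k),\qquad
 D(T_k)-D(u_k)\leq(m+1)(T_k-u_k-z_k).
\]
Taking these with weights $\gamma$ and $1-\gamma$, we get
\[
 D(T_k)-D(u_k)\leq s(T_k-u_k)-(s-\gamma m)z_k.
\]
By the definitions of $E$ and $\eta$, we also have $D(t)-st=\gamma S(t)-s\eta(t)-E(t)$. Hence, for large $k$,
\begin{equation}\label{eq:slack}
 0\leq D(T_k)-sT_k\leq\gamma(a_k+b_k+mz_k)-sH_k-E(u_k).
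\end{equation}

There are two bounds for $b_k$. Lemma~\ref{lem:depth} gives $b_k\leq\eta(u_k)/\theta$. By (S1),
\[
 a_k+(m+1)b_k\leq mu_k=m\bigl(a_k+b_k+\eta(u_k)\bigr),
\]
so $b_k\leq(m-1)a_k+m\eta(u_k)$. Since $m<1/\theta$, these imply
\[
 b_k+mz_k\leq\min\{H_k/\theta,\ (m-1)a_k+mH_k\}.
\]
Set
\[
 x_k=\frac{\theta a_k}{H_k},\qquad e_k=\frac{E(u_k)}{a_k}.
\]
Dividing \eqref{eq:slack} by $H_k/\theta$ yields
\begin{equation}\label{eq:rec1}
 x_ke_k\leq\gamma\bigl(x_k+\beta(x_k)\bigr)-s\theta.
\end{equation}
Here $0<x_k\leq a_k/a_{k+1}\leq1$ by Lemma~\ref{lem:cycle}(b). Part (c) of that lemma shows that $e_k>0$ for large $k$, and then that
\begin{equation}\label{eq:rec2}
 e_{k+1}\geq\psi+x_ke_k.
\end{equation}

Because $x+\beta(x)\leq m(x+\theta)$ and $\gamma m<s$, inequality \eqref{eq:rec1} gives $e_k\leq m$. Thus $e=\limsup e_k$ is finite. Choose a subsequence along which $e_k\to e$ and $x_k$ tends to some $x\in[0,1]$. By \eqref{eq:rec2}, we have $e\geq\psi+xe$. Hence $x<1$ and $e\geq\psi/(1-x)$. Passing to the limit in \eqref{eq:rec1} gives
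\[
 \frac{\psi x}{1-x}\leq(m+1-s)\bigl(x+\beta(x)\bigr)-s\theta,
\]
which says that $s\leq F(x)$.
\end{proof}

\section{Dimension formulas for exponents above one}\label{sec:above}

Throughout this section $m\geq2$ and $\omega>1$. We keep the notation $\theta$, $\psi$, $\beta$ and $F$.

\begin{lemma}[Maximum of $F$]\label{lem:max}
Let $1<\omega<1+1/m$ and $x_*=(1-m\theta)/(m-1)$. The maximum of $F$ on $[0,1)$ is $\Delta_m(\omega)$, and it is attained in $(0,x_*]$. On $(1,\infty)$, the function $\Delta_m$ is continuous and strictly decreasing, and
\begin{equation}\label{eq:floor}
 \Delta_m(\omega)\geq\min\{m,(m+1)/\omega\}.
\end{equation}
\end{lemma}

\begin{proof}
The two expressions in the definition of $\beta$ agree at $x_*\in(0,1)$. Put $\alpha=(m+1)\theta$. Then
\begin{equation}\label{eq:corner}
 1-x_*=\frac\psi{m-1},\qquad
 \alpha+mx_*=\frac{m+1-\omega}{m-1},\qquad
 F(x_*)=m+\frac{m+1-m\omega}{m+1-\omega}>m.
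\end{equation}

For $x\geq x_*$ we have $\beta(x)=1$. The numerator of $F(x)$ minus $F(x_*)$ times its denominator then has derivative
\[
 m+1-F(x_*)-\frac\psi{(1-x)^2}<1-\frac{(m-1)^2}\psi<0,
\]
since $\psi<m-1$. Thus $F(x)\leq F(x_*)$ on $[x_*,1)$.

For $x\leq x_*$ we have $F(x)=m+1-g(x)$, where
\begin{equation}\label{eq:g}
 g(x)=\frac{\alpha+\psi x/(1-x)}{\alpha+mx}
 =\frac1{\alpha+m}\left(\frac{m\psi}{m(1-x)}+\frac{\alpha(\omega+1)}{\alpha+mx}\right).
\end{equation}
The function $g$ is strictly convex on $[0,1)$ and tends to infinity at $1$. Also $g'(0)<0$, because $\alpha\psi<m$. So $g$ has a unique critical point $x_0\in(0,1)$. The two denominators inside the parentheses have sum $\alpha+m$, and the equality case of the Cauchy--Schwarz inequality gives
\[
 g(x_0)=\left(\frac{\sqrt{m\psi}+\sqrt{\alpha(\omega+1)}}{\alpha+m}\right)^2.
\]
By \eqref{eq:corner}, the derivative $g'(x_*)$ has the sign of $(m+1-\omega)^2-m\alpha(\omega+1)\psi$. Comparing with \eqref{eq:threshold}, we see that $x_0\leq x_*$ exactly when $\omega\leq\omega_m$, with equality at $\omega_m$. The maximum of $F$ is therefore $m+1-g(x_0)$ for $\omega\leq\omega_m$ and $F(x_*)$ for $\omega\geq\omega_m$. These are the first two expressions in \eqref{eq:Delta}.

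This also proves continuity at $\omega_m$. At $1+1/m$, the second and third expressions in \eqref{eq:Delta} both equal $m$. Inequality \eqref{eq:floor} follows from \eqref{eq:corner}. Finally, for $0<x\leq x_*$,
\[
 F(x)-m=\frac{x\bigl(m-\psi/(1-x)\bigr)}{\alpha+mx}.
\]
When this quantity is positive, decreasing $\omega$ strictly increases it, and also increases $x_*$. Hence $\Delta_m$ is strictly decreasing.
\end{proof}

\begin{proof}[Upper bounds in Theorems~\ref{thm:two} and~\ref{thm:above}]
Let $P$ be an $m$-system with $P_1$ unbounded and $\wh(P)\geq\omega$.

Suppose first that $P$ is reduced. For $1<\omega'<\omega$, a translate of $P$ is $\omega'$-admissible on a half-line. Lemmas~\ref{lem:one}, \ref{lem:many} and~\ref{lem:max} give $\ld(P)\leq\Delta_m(\omega')$. Letting $\omega'\to\omega$, we obtain
\begin{equation}\label{eq:upper}
 \ld(P)\leq\Delta_m(\omega).
\end{equation}

Suppose now that $P$ is not reduced. The functions $t-P_i(t)$ are nondecreasing, the first is unbounded, and the last is eventually constant. If $i$ is the largest index for which $t-P_i(t)$ is unbounded, then $P_{i+1}-P_i\to\infty$. Thus $P$ is trivially singular.

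On a half-line where $P_d'=1$, delete $P_d$ and add a common constant to the other coordinates to restore (S1). The result is an $(m-1)$-system with the same exponent and, by \eqref{eq:delta}, the same contraction rate. Repeating this, we reach a reduced $k$-system with $k<m$. We have $k\geq1$, because $P_1$ is unbounded.

If $\wh(P)>\max\{1,2/k\}$, apply Lemma~\ref{lem:one} to translates of this $k$-system, with exponents tending to $\wh(P)$ from below. Together with \eqref{eq:floor}, this gives
\[
 \ld(P)\leq\min\Bigl\{k+1,\frac{k+2}\omega\Bigr\}\leq\Delta_m(\omega).
\]
The only other possibility is that $k=1$ and $\wh(P)\leq2$. A $1$-system satisfies $P_1(t)\leq t/3$ and $\delta\leq2$, so then $\wh(P)=2$ and $\ld(P)\leq2$.

We have proved \eqref{eq:upper} except for certain trivially singular systems of exponent exactly $2$, and these satisfy $\ld(P)\leq2$. They can occur only if $\omega\leq2$. In that range $\Delta_m(\omega)\geq2$, unless $m=2$ and $\omega>3/2$. All the upper bounds now follow from \eqref{eq:VP}.
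\end{proof}

\begin{proof}[Lower bounds in Theorems~\ref{thm:two} and~\ref{thm:above}]
Fix $0<x<1/(1+\psi)$ and write $\beta=\beta(x)$. Since
\begin{equation}\label{eq:positive}
 (m-1)x+m\theta-(1+\psi)x=m\theta(1-x)>0,
\end{equation}
we have $\beta>(1+\psi)x$. We shall construct a system that is not trivially singular and satisfies $\wh(P)=\omega$ and $\ld(P)=F(x)$.

\smallskip
\noindent\textit{One period.}
The coordinates $P_3,\ldots,P_d$ will always be equal. At time $(1+\omega)x$, start from
\[
 P_1=P_2=x,\qquad P_3=(1+\psi/m)x,
\]
and pass through the following five phases, omitting any of length zero.
\[
 \renewcommand{\arraystretch}{1.5}
 \begin{array}{c|c|ccc|c}
 \text{phase}&\text{length}&P_1'&P_2'&P_3'&\delta\\ \hline
 \mathrm{I}&\psi x&0&1&\frac{m-1}m&m\\
 \mathrm{II}&\frac{m+1}m\bigl(\beta-(1+\psi)x\bigr)&0&\frac m{m+1}&\frac m{m+1}&m\\
 \mathrm{III}&\frac1m\bigl((m-1)x+m\theta-\beta\bigr)&0&0&1&0\\
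 \mathrm{IV}&\beta-x&1&0&\frac{m-1}m&m+1\\
 \mathrm{V}&2(1-\beta)&\frac12&\frac12&\frac{m-1}m&m+1
 \end{array}
\]
In phase I, the coordinate $P_2$ leaves $P_1$ and catches up with $P_3$. In phase II, it rises together with $P_3$ to the level $\beta$. By \eqref{eq:positive}, phase III ends at time
\[
 T=\theta+x+\beta.
\]
In phase IV, the coordinate $P_1$ catches up with $P_2$, and in phase V they rise together. The period ends at time $1+\omega$, with $P_1=P_2=1$. Thus the final time and position are $x^{-1}$ times the initial ones. The last column of the table follows from \eqref{eq:delta}.

\smallskip
\noindent\textit{Concatenation.}
Extend $P$ to later times by $P(t/x)=P(t)/x$. From time $0$ to the end of the first occurrence of phase I, use instead
\[
 P_1(t)=\min\{mt/d,x\},\qquad P_2(t)=\cdots=P_d(t)=\frac{mt-P_1(t)}{m+1}.
\]
The resulting map on $[0,\infty)$ is continuous and satisfies (S1) and (S2). On each maximal interval where $P_1<P_2$, the slope of $P_1$ is first $0$ and then $1$. Each maximal interval where $P_2<P_3$ consists of phases III, IV, V and I, in which $P_1+P_2$ has slopes $0,1,1,1$. Hence (S3) holds.

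Every gap vanishes in every period, so $P$ is not trivially singular. The function $P_1(t)-t/(1+\omega)$ vanishes at the ends of each later period. It decreases in phases I--III and increases in phases IV and V, because $\omega>1$. Therefore $\wh(P)=\omega$.

\smallskip
\noindent\textit{The contraction average.}
The function $E=(m+1)(P_1+P_2)-D$ has slope $1$ in phase I and slope $0$ in the other phases. At the times $T_k=x^{-k}T$, it follows that
\[
 E(T_k)=x^{-k}\frac{\psi x}{1-x}+O(1),\qquad D(T_k)=F(x)T_k+O(1).
\]
On $[T_k,T_{k+1}]$, the successive values of $\delta$ are $m+1,m+1,m,m,0$. Thus $D$ is concave there, and $D(t)\geq F(x)t-O(1)$ for all $t$. This proves that $\ld(P)=F(x)$.

By \eqref{eq:VP}, we conclude that $\dimH\cL_m^*(\omega)\geq F(x)$ for $0<x<1/(1+\psi)$. If $\omega\geq1+1/m$, then $\beta=1$ and $F(x)\to(m+1)/\omega$ as $x\to0$. If $\omega<1+1/m$, then \eqref{eq:positive} at $x=x_*$ shows that $x_*<1/(1+\psi)$, so we may take the maximizing point from Lemma~\ref{lem:max}. In both cases
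\[
 \dimH\cL_m^*(\omega)\geq\Delta_m(\omega),
\]
and $\cL_m^*(\omega)$ is contained in each of the other three sets.

\smallskip
\noindent\textit{The exceptional exponent.}
A $2\times2$ matrix whose second row is zero has the same uniform exponent as its first row. This exponent is $2$ for almost every first row. Hence $\dimH\cL_2(2)\geq2$, and $\dimH\cU_2(\omega)\geq2$ for $\omega\leq2$. This completes the proof of both theorems.
\end{proof}

\section{The dimension formula for exponents below one}\label{sec:below}

Let $2/m<\omega<1$, and again put $\psi=m\omega-2$. For $0<x<1$, define
\[
 K(x)=\frac{x\bigl(d-m(x+\omega)\bigr)}{(1-x)(x+\omega)}.
\]
Then
\begin{equation}\label{eq:K}
 m-K(x)=\frac{m\omega-2x}{(1-x)(x+\omega)}
 =\frac1{1+\omega}\left(\frac\psi{1-x}+\frac{d\omega}{x+\omega}\right).
\end{equation}
By the Cauchy--Schwarz inequality, the maximum $\kappa$ of $K$ and the point $x_0$ at which it is attained are given by
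\begin{equation}\label{eq:kappa}
 \kappa=m-\left(\frac{\sqrt\psi+\sqrt{d\omega}}{1+\omega}\right)^2,\qquad
 1-x_0=\frac{(1+\omega)\sqrt\psi}{\sqrt\psi+\sqrt{d\omega}}.
\end{equation}
Here $0<x_0<1$, since $\omega\psi<d$. The dimension asserted in Theorem~\ref{thm:below} is $m+\kappa$.

\begin{lemma}[Bound from the lower resting level]\label{lem:below}
Every $\omega$-admissible $m$-system satisfies
\[
 \ld(P)\leq m+\max\{\kappa,2/\omega\}.
\]
\end{lemma}

\begin{proof}
Put $M=\max\{\kappa,2/\omega\}$ and $N(t)=D(t)-mt$. Suppose that $s>0$ and $N(t)\geq st$ for large $t$. We must show that $s\leq M$.

By \eqref{eq:cost}, we have $N'\leq m-c_1$. If $P_1'<1$, then the lowest block $B$ has $q_B>0$, so $c_1=m-p_B$. By \eqref{eq:size} and \eqref{eq:admissible}, in this case
\begin{equation}\label{eq:slow}
 N'(t)\leq|B|\,P_1'(t)\leq\frac2\omega(1+\omega)P_1'(t)\leq M\frac t{P_1(t)}P_1'(t).
\end{equation}

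Next let $[T,T')$ be a maximal interval on which $P_1'=1$. It is bounded by \eqref{eq:admissible}. Write $a=P_1(T)$ and $a'=P_1(T')$. We claim that
\begin{equation}\label{eq:fast}
 N(T')-N(T)\leq M\frac Ta(a'-a).
\end{equation}
Since $P_1'(T')<1$, we have $r_1(T')=a'$. Lemma~\ref{lem:rest} and the identity $\Phi_{a'}(t)=mt-da'+\sum_i(a'-P_i(t))_+$ give
\[
 N(T')-N(T)\leq m(T'-T)-\Phi_{a'}(T')+\Phi_{a'}(T)=\sum_{i=1}^d\bigl(a'-P_i(T)\bigr)_+.
\]
Call the last sum $\Sigma$. Note that $a\leq P_i(T)\leq T$ and $T-a=T'-a'\geq\omega a'$.

If $a'\geq T$, put $x=a/a'$. Then $T\geq(x+\omega)a'$, and
\[
 \Sigma=da'-mT\leq a'\bigl(d-m(x+\omega)\bigr)=K(x)\frac{x+\omega}x(a'-a)\leq M\frac Ta(a'-a).
\]
If $a'<T$, the convex function $y\mapsto(a'-y)_+$ lies below its chord on $[a,T]$. Therefore
\[
 \Sigma\leq\frac{a'-a}{T-a}\sum_{i=1}^d\bigl(T-P_i(T)\bigr)=\frac{2T(a'-a)}{T-a}\leq\frac2\omega\,\frac Ta(a'-a).
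\]
This proves \eqref{eq:fast}.

Let $Z$ be the closure of the unbounded set $\{t:P_1'(t)<1\}$, and put
\[
 \nu=\limsup_{t\in Z,\ t\to\infty}\frac{N(t)}{P_1(t)}.
\]
Then $\nu>0$, and $\nu$ is finite because $N'\leq dP_1'$ at all times. Fix $\nu'>\nu$. For large $t\in Z$ we have $st\leq N(t)\leq\nu'P_1(t)$, so $t/P_1(t)\leq\nu'/s$. This applies in particular to all sufficiently late left endpoints $T$ above. Integrating \eqref{eq:slow} and summing \eqref{eq:fast}, we obtain
\[
 N(t)\leq\frac{M\nu'}sP_1(t)+O(1)\qquad(t\in Z).
\]
Hence $\nu\leq M\nu'/s$. Letting $\nu'\to\nu$ gives $s\leq M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Condition \eqref{eq:range} says that $\psi(1-\sqrt\omega)^2\geq2\omega$. Since
\[
 (1+\omega-\sqrt\omega)^2=\omega+(1+\omega)(1-\sqrt\omega)^2,
\]
it is equivalent to
\begin{equation}\label{eq:range2}
 (1+\omega-\sqrt\omega)\sqrt\psi\geq\omega\sqrt d.
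\end{equation}
By \eqref{eq:kappa}, this is in turn equivalent to $\kappa\geq2/\omega$. Also $1+\omega-\sqrt\omega<1$, so \eqref{eq:range2} implies $\sqrt\psi\geq\omega\sqrt{d\omega}$, that is, $x_0\leq1-\omega$.

\smallskip
\noindent\textit{Upper bound.}
Let $P_1$ be unbounded and $\wh(P)\geq\omega$. Apply Lemma~\ref{lem:below} to translates of $P$, with exponents tending to $\omega$ from below. The bound in that lemma is continuous in the exponent, so $\ld(P)\leq m+\kappa$. By \eqref{eq:VP}, we get $\dimH\cU_m(\omega)\leq m+\kappa$.

\smallskip
\noindent\textit{The system for the lower bound.}
Put $x=x_0$. For $k\geq0$, set
\[
 a_k=x^{-k},\qquad T_k=a_k+\omega a_{k+1}\leq a_{k+1},
\]
and let $Y_k(t)$ be the length of $[a_k,T_k]\cap[0,t]$. The intervals $[a_k,T_k)$ are disjoint. Thus $\sum_kY_k(t)\leq t$, and at most one $Y_k$ is increasing at any time. For $t>0$, let $W(t)$ be the positive solution of
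\[
 d\,W+\sum_k\bigl(Y_k(t)-W\bigr)_+=2t.
\]
There is exactly one, because the left side is convex in $W$, is less than $2t$ at $W=0$, and tends to infinity. Put $W(0)=0$.

Let $J(t)=\{k:Y_k(t)>W(t)\}$ and $r=|J(t)|$. Then
\[
 (d-r)W(t)=2t-\sum_{k\in J(t)}Y_k(t)\geq t\geq rW(t),
\]
so $r\leq d/2$ and $d-r\geq2$. It follows that
\[
 W(t)=\min_{|J|<d}\frac{2t-\sum_{k\in J}Y_k(t)}{d-|J|}.
\]
In particular, $W$ is continuous and piecewise linear. Its slope is almost everywhere $1/(d-r)$ or $2/(d-r)$, and so lies in $(0,1]$.

Let $P(t)$ be the increasing rearrangement of the numbers $t-Y_k(t)$, $k\in J(t)$, together with $d-r$ copies of $t-W(t)$. Then $P$ is continuous and piecewise linear, and it satisfies (S1) and (S2). On an interval where $P_j<P_{j+1}$, the first $j$ coordinates are the functions $t-Y_k(t)$ for a fixed set of indices $k$ with $Y_k>0$. Each $Y_k$ is concave with integer slopes on the set where it is positive. This proves (S3).

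For $k\geq1$, the function $Y_k$ is the largest of the $Y_j$ on $[(1+\omega)a_k,(1+\omega)a_{k+1}]$. It equals $\omega t/(1+\omega)$ at both endpoints and is at least this large in between. Since $\omega/(1+\omega)>2/d\geq W(t)/t$, we have $P_1=t-Y_k$ on this interval. Hence $\wh(P)=\omega$.

The continuous function $t-\max\{Y_k(t),W(t)\}$ is at every time equal to a coordinate of $P$. It equals $P_d$ at time $a_k$ and $P_1$ at time $T_k$. So every gap vanishes somewhere in $[a_k,T_k]$, and $P$ is not trivially singular.

\smallskip
\noindent\textit{The contraction average.}
On $[T_{k-1},T_k]$, only $Y_k$ can increase. Since $W'\leq1$, the index $k$ belongs to $J(t)$ on a terminal subinterval. Before that subinterval, both resting levels lie in the highest block, so $\delta=2m$. Moreover $P_d\leq t-Y_k\leq a_k$ there, so $\Phi_{a_k}=0$. On the terminal subinterval we have $r_1=a_k$ and $c_2=0$, and almost everywhere
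\[
 c_1=\Phi_{a_k}'=m-\#\{j<k:t-Y_j(t)<a_k\}.
\]
The right side is nondecreasing in $t$. Thus $D$ is concave on $[T_{k-1},T_k]$, and
\[
 \int_{T_{k-1}}^{T_k}(2m-\delta)\,dt=\Phi_{a_k}(T_k)=mT_k-da_k=\frac{m\omega-2x}{x+\omega}\,T_k.
\]
Summing this geometric progression and using \eqref{eq:K}, we get $D(T_k)=(m+\kappa)T_k+O(1)$. Concavity then gives $\ld(P)=m+\kappa$.

By \eqref{eq:VP}, we have $\dimH\cL_m^*(\omega)\geq m+\kappa$. All four sets in the theorem contain $\cL_m^*(\omega)$ and are contained in $\cU_m(\omega)$, so the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baker1} R.~C. Baker, \emph{Singular $n$-tuples and Hausdorff dimension}, Math. Proc. Cambridge Philos. Soc. \textbf{81} (1977), 377--385.

\bibitem{Baker2} R.~C. Baker, \emph{Singular $n$-tuples and Hausdorff dimension. II}, Math. Proc. Cambridge Philos. Soc. \textbf{111} (1992), 577--584.

\bibitem{BCC} Y.~Bugeaud, Y.~Cheung and N.~Chevallier, \emph{Hausdorff dimension and uniform exponents in dimension two}, Math. Proc. Cambridge Philos. Soc. \textbf{167} (2019), 249--284; arXiv:1610.06374.

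\bibitem{Cheung} Y.~Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. (2) \textbf{173} (2011), 127--167.

\bibitem{CC} Y.~Cheung and N.~Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. \textbf{165} (2016), 2273--2329.

\bibitem{DFSU2017} T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, \emph{A variational principle in the parametric geometry of numbers, with applications to metric Diophantine approximation}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 835--846; arXiv:1704.05277.

\bibitem{DFSU} T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. \textbf{437} (2024), 109435; arXiv:1901.06602.

\bibitem{KKLM} S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. \textbf{133} (2017), 253--277.

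\bibitem{Mirzadeh} S.~Mirzadeh, \emph{Exact dimensions for $k$-singularity and arbitrary windows of successive minima}, preprint (2026), arXiv:2611.30847.

\bibitem{Roy} D.~Roy, \emph{On Schmidt and Summerer parametric geometry of numbers}, Ann. of Math. (2) \textbf{182} (2015), 739--786.

\bibitem{Rynne} B.~P. Rynne, \emph{A lower bound for the Hausdorff dimension of sets of singular $n$-tuples}, Math. Proc. Cambridge Philos. Soc. \textbf{107} (1990), 387--394.

\bibitem{SS} W.~M. Schmidt and L.~Summerer, \emph{Parametric geometry of numbers and applications}, Acta Arith. \textbf{140} (2009), 67--91.

\end{thebibliography}
\end{document}
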